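\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\ue}{{\underline{\eta}}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
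\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title{Hurwitz cycles and theta characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cover of the projective line with odd ramification indices carries a theta characteristic, whose parity splits the Hurwitz space in two. We prove that both parts have tautological Chow classes on $\Mbar_{g,n}$, and that over curves of compact type the Hurwitz cycle is distributed equally among the $4^g$ theta characteristics. For every odd ramification profile, this determines the numbers of even and odd covers from a general curve in terms of their sum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Results}
Let $\ue=(\eta^0,\dots,\eta^k)$ be partitions of $d$. The curves that cover $\BP^1$ with ramification profile $\ue$ define a Hurwitz cycle,
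\[
\sH_\ue\in \CH^*(\Mbar_{g,n}),
\]
which is tautological by a theorem of Faber and Pandharipande \cite{FaP}. Hurwitz spaces are often disconnected, and this theorem concerns the sum of their components.

The classical invariant that separates components is defined when all parts of $\ue$ are odd. The ramification divisor $R$ of a cover $f\colon C\to\BP^1$ is then divisible by two, and
\[
\theta_f=\CO_C(R/2)\otimes f^*\CO(-1)
\]
is a theta characteristic. Its parity is constant in families \cite{Mu1}, and is equivalent to the lifting invariant of the monodromy \cite{Se}. Hence the cycle splits into an even and an odd part,
\[
\sH_\ue=\sH^+_\ue+\sH^-_\ue .
\]
For covers of positive genus with $3$-cycle ramification and degree $d\geq5$, Fried \cite{Fr} proved that the two parts are exactly the connected components. If all branch points are fixed, the difference of the two parts is a spin Hurwitz number, computed in \cite{EOP,Gu}. We study the cycles themselves.

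Our main result, Theorem \ref{equi}, states that over curves of compact type the lift of $\sH_\ue$ given by $\theta_f$ is rationally equivalent to the average of all $4^g$ lifts. In particular,
\[
\sH^\pm_\ue=\frac{2^g\pm1}{2^{g+1}}\cdot\sH_\ue\ \in \CH^*(M^\ct_{g,n}).
\]
This identity fails on $\Mbar_{g,n}$. There we prove that $\sH^+_\ue$ and $\sH^-_\ue$ are tautological, Theorem \ref{taut}. Both theorems hold for all odd profiles, with arbitrary conditions on the branch points.

Theorem \ref{equi} has the following consequences:
\begin{itemize}
\item[(1)] If a general curve admits a cover with a given odd profile, then all of its theta characteristics arise from such covers. If there are finitely many covers, each arises equally often.
\item[(2)] For $g\geq3$, each of Fried's two components dominates $M_g$ exactly when $d\geq 2g+1$. This was known for their union \cite{MV}, and for individual components in large degree \cite{AP,Fr}.
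\item[(3)] The alternating Catalan numbers of \cite{FMNP} split explicitly into an even and an odd count.
\end{itemize}
An instance of (1) in genus one appears in \cite{FMNP}, where the sixteen odd covers of degree four from a general pointed elliptic curve are found four at a time.

\subsection{Methods}
We pass from a cover $f$ to the differential $df$. A Hurwitz space then becomes a linear subvariety of a stratum of differentials. Its closure in the space of multi-scale differentials \cite{BCGGM} was described by Benirschke, Dozier and Grushevsky \cite{BDG}. Benirschke \cite{Be} expressed classes of loci of exact differentials through divisor classes, and used this to reprove the theorem of \cite{FaP}. We need an explicit form of his result, Proposition \ref{product}, which we prove by rescaling periods as in \cite{CMZ}. Theorem \ref{taut} follows by combining it with the theorem of Holmes, Politopoulos and Sauvaget \cite{HPS} on spin components of strata, and with Wong's description \cite{Wo} of the parity on the boundary.

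Theorem \ref{equi} needs another argument, because strata of differentials are not equidistributed. We replace the stratum by the zero locus of an Abel--Jacobi section, whose virtual class is equidistributed. This locus has extra components, described by star-shaped graphs in \cite{FP}. We show that they do not contribute to the Hurwitz cycle.

\section{Spin Hurwitz cycles}

We work over $\BC$. Chow groups have rational coefficients, and source curves are connected.

\subsection{Odd covers}\label{odd}
Let $k\geq2$, and let $\ue=(\eta^0,\dots,\eta^k)$ be partitions of $d$ with odd parts. The partition $(1^d)$ is allowed. We define $n$ and $g$ by
\[
n=\sum_i \ell(\eta^i),\qquad 2g-2=-2d+\sum_i\big(d-\ell(\eta^i)\big),
\]
and assume $g\geq 0$. The $n$ markings are labelled by the parts $\eta^i_j$. Let
\[
H_\ue\subset M_{g,n}
\]
be the locus of curves admitting a map $f\colon C\to\BP^1$ for which every divisor $\sum_j\eta^i_jp_{ij}$ is a fiber. It is smooth of dimension $k-2$, or empty. The images of these fibers define a point of $M_{0,k+1}$.

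Let $\Hbar_\ue$ be the closure of $H_\ue$ in $\Mbar_{g,n}\times\Mbar_{0,k+1}$, with projections
\[
\pi\colon \Hbar_\ue\to\Mbar_{g,n},\qquad \rho\colon\Hbar_\ue\to\Mbar_{0,k+1}.
\]
It is the birational image of the space of admissible covers with labelled fibers. We write $\Hbar^{\,\pm}_\ue$ for the closure of the locus where $(-1)^{h^0(\theta_f)}=\pm1$.

\begin{definition}
For $\alpha\in\CH^*(\Mbar_{0,k+1})$, we set
\[
\sH^\pm_\ue(\alpha):=\pi_*\big(\rho^*\alpha\cap[\Hbar^{\,\pm}_\ue]\big),\qquad \sH_\ue(\alpha):=\sH^+_\ue(\alpha)+\sH^-_\ue(\alpha).
\]
\end{definition}

We place the fiber $\eta^0$ over $\infty$. The differential $df$ then has order
\begin{equation}\label{signature}
-\eta^0_j-1\ \text{ at } p_{0j},\qquad \eta^i_j-1\ \text{ at } p_{ij}\ \text{ for } i\geq1 .
\end{equation}
We denote these even integers by $m_1,\dots,m_n$, and the markings by $p_1,\dots,p_n$. In this notation, $\theta_f=\CO_C(\sum \frac{m_i}{2}p_i)$.

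\subsection{Theta characteristics in compact type}\label{theta}
Let $M:=M^\ct_{g,n}$, and let $J\to M$ be the universal Jacobian. The line bundle $\omega_C(-\sum m_ip_i)$ defines a section of $J$ over smooth curves. After twisting by components, it extends to a section $\sigma\colon M\to J$. We set
\[
S:=M\times_{\sigma,J,[2]}J,\qquad q\colon S\to M,\qquad \sigma'\colon S\to J,
\]
so that $2\sigma'=\sigma q$. The map $q$ is finite \'etale of degree $4^g$. A point of $S$ over a smooth curve is a square root $L$ of $\omega_C(-\sum m_ip_i)$, or equivalently a theta characteristic $L(\sum\frac{m_i}{2}p_i)$.

Over the zero locus
\[
X:=\sigma^{-1}(0),
\]
the trivial square root defines a section $\iota\colon X\to S$. It sends a cover $f\in H_\ue$ to $\theta_f$. The space $\Hbar^{\,\ct}_\ue:=\pi^{-1}(M)$ maps properly to $X$.

\begin{definition}
The lifted Hurwitz cycle is
\[
\widetilde{\sH}_\ue(\alpha):=\iota_*\pi_*\big(\rho^*\alpha\cap[\Hbar^{\,\ct}_\ue]\big)\in\CH^*(S).
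\]
\end{definition}

\subsection{Main results}

\begin{theorem}\label{equi}
For every $\alpha$, we have
\[
\widetilde{\sH}_\ue(\alpha)=4^{-g}\cdot q^*\,\sH_\ue(\alpha)_{|M}\ \in\CH^*(S).
\]
Consequently,
\[
\sH^\pm_\ue(\alpha)_{|M}=\frac{2^g\pm1}{2^{g+1}}\cdot \sH_\ue(\alpha)_{|M}.
\]
\end{theorem}

\begin{theorem}\label{taut}
For every $\alpha$, the classes $\sH^+_\ue(\alpha)$ and $\sH^-_\ue(\alpha)$ lie in the tautological ring $R^*(\Mbar_{g,n})\subset\CH^*(\Mbar_{g,n})$.
\end{theorem}

\begin{remark}
Theorem \ref{equi} does not extend to $\Mbar_{g,n}$. For $\ue=((3),(3),(3))$ there is one cover, of genus one, and its theta characteristic is trivial. Hence $\sH^+_\ue(1)=0$, while $\sH^-_\ue(1)$ is a zero-cycle of positive degree.
\end{remark}

\begin{remark}\label{strata}
The analogue of Theorem \ref{equi} for strata of differentials is false. In genus one, the stratum $(2,-2)$ consists of the three non-zero $2$-torsion points. It is entirely even, and its class on $M^\ct_{1,2}$ is non-zero. The odd theta characteristic is carried by an extra component of $X$, on which the two markings collide.
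\end{remark}

\section{Periods}\label{sectionperiods}

In this section, $m=(m_1,\dots,m_n)$ is any signature with $\sum m_i=2g-2$, all $m_i\neq-1$, and $2g-2+n>0$. Let $P$ be the set of markings with $m_i<0$, and let $Z$ be the set of the other markings. We fix a partition into non-empty subsets,
\[
Z=Z_1\sqcup\dots\sqcup Z_k .
\]

\subsection{Multi-scale differentials}
Let $B\subset M_{g,n}$ be the stratum of differentials with divisor $\sum m_ip_i$, up to scale. We recall the properties of its compactification $\Bbar$ by multi-scale differentials, see \cite{BCGGM} and \cite[Sections 3--6]{CMZ}.

The space $\Bbar$ is a smooth proper Deligne--Mumford stack with normal crossing boundary. It has a map $\pi\colon\Bbar\to\Mbar_{g,n}$ and a tautological line bundle $\CO(-1)$, with first Chern class $\xi$.

A point of $\Bbar$ consists of a stable curve whose components are arranged in levels $0,\dots,L$, a non-zero differential on each component, given up to one scalar per level, and finite gluing data called prong-matchings. We count levels from the top. At a vertical node $e$, the orders are $\kappa_e-1$ on the upper branch and $-\kappa_e-1$ on the lower one, with $\kappa_e\geq1$. At a horizontal node, both branches have simple poles. A boundary stratum without horizontal nodes has codimension $L$, and the map that records the projectivised differential on each level is unramified on it.

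A graph $\Gamma$ with two levels and no horizontal edges defines a smooth divisor $D_\Gamma$. We reserve the letter $\Gamma$ for such graphs, and set
\[
\ell_\Gamma:=\operatorname{lcm}_e(\kappa_e),\qquad \sD_\Gamma:=\ell_\Gamma D_\Gamma .
\]
A point with levels $0,\dots,L$ lies on exactly $L$ of these divisors. Their graphs $\Gamma_1,\dots,\Gamma_L$ separate the levels $<i$ from the levels $\geq i$. Let $\tau_i$ be a local equation of $\sD_{\Gamma_1}+\dots+\sD_{\Gamma_i}$, with $\tau_0=1$, and let $\omega$ be a local generator of $\CO(-1)$. Near the point, the following hold:
\begin{itemize}
\item Away from $P$ and the components of level $<i$, the form $\omega/\tau_i$ is a regular section of the relative dualising sheaf. It restricts to the given differential on level $i$, and to zero on lower levels.
\item A node joining levels $i<i'$ has an equation $xy=u_e$, where $u_e^{\kappa_e}$ equals $\tau_{i'}/\tau_i$ up to a unit.
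\end{itemize}
Taking the leading coefficient of $\omega$ at $p_1$ gives
\begin{equation}\label{xi}
\xi=(m_1+1)\psi_1-\sum_{p_1\text{ on the lower level of }\Gamma}\sD_\Gamma .
\end{equation}

\subsection{Exact differentials}
Consider the local systems on $B$,
\[
\BH:=H_1(C\setminus P,Z;\BQ),\qquad \BK:=\ker\big(\BH\xrightarrow{\ \partial\ }\BQ^Z\to\BQ^k\big),
\]
where the second map sums over each $Z_i$. Periods over $\BH$ are local coordinates on the cone over $B$, so $\BH$ has rank $\dim B+1$. Let $N$ be the rank of $\BK$.

Let $H\subset B$ be the locus where all periods over $\BK$ vanish, and let $\widehat H$ be its closure in $\Bbar$. Thus $H$ parametrises differentials $df$ with $f$ constant on each $Z_i$. We use two cases:
\begin{itemize}
\item For the signature (\ref{signature}) and $Z_i=\{p_{ij}\}_j$, the function $f$ has degree $d$, and the multiplicities of $f$ along $Z_i$ add up to $d$. Hence the $Z_i$ are distinct fibers, and $H=H_\ue$.
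\item If $P=\emptyset$ and the $Z_i$ are singletons, then $\BK=H_1(C;\BQ)$ and $H=\emptyset$.
\end{itemize}

Near $D_\Gamma$, the vanishing cycles of $\Gamma$ cut a smooth curve into an upper part and a lower part $C^\bot$. Let $\BH_\Gamma\subset\BH$ be the image of $H_1(C^\bot\setminus P,Z\cap C^\bot;\BQ)$. We set
\[
\BK_\Gamma:=\BK\cap\BH_\Gamma,\qquad r_\Gamma:=\operatorname{rk}\BK_\Gamma .
\]
The number $r_\Gamma$ is topological and depends only on $\Gamma$.

\begin{definition}\label{defP}
We define
\[
E_a:=\sum_{r_\Gamma\geq a}\sD_\Gamma,\qquad \sP:=\prod_{a=1}^N(-\xi-E_a).
\]
\end{definition}

\begin{proposition}\label{product}
The stack $\widehat H$ is smooth, transverse to the boundary strata, and disjoint from the locus of curves with a horizontal node. Its class is
\[
[\widehat H]=\sP\ \in\CH^N(\Bbar).
\]
\end{proposition}

We prove it in the next two subsections, by exhibiting $\widehat H$ as the zero locus of a section of a vector bundle.

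\subsection{The bundle}
The local monodromies at the boundary are products of Dehn twists, and hence unipotent. Let $\CK$ be the Deligne extension of $\BK$ to $\Bbar$. Let $\CK_\Gamma\subset\CK$ be the Deligne extension of $\BK_\Gamma$, defined in an analytic neighbourhood of $D_\Gamma$. Coherent analytic sheaves on the proper stacks $\Bbar$ and $D_\Gamma$ are algebraic by GAGA.

\begin{lemma}\label{flat}
We have $\ch(\CK)=N$ and $\ch(\CK_{\Gamma|D_\Gamma})=r_\Gamma$.
\end{lemma}

\begin{proof}
Consider the filtration $\mathbb{A}\subset\mathbb{A}'\subset\BK_\Gamma$. Here $\mathbb{A}'$ is the image of $H_1(C^\bot\setminus P;\BQ)$, and $\mathbb{A}$ is spanned by the vanishing cycles of $\Gamma$ and the loops around the poles in $C^\bot$. Deligne extension is exact, so it suffices to treat the graded pieces. We may also pass to the finite \'etale cover of $D_\Gamma$ on which the graph $\Gamma$ is labelled.

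The quotient $\BK_\Gamma/\mathbb{A}'$ embeds in $\BQ^Z$, and $\mathbb{A}$ is spanned by labelled loops. Both are therefore constant. The quotient $\mathbb{A}'/\mathbb{A}$ has no monodromy around $D_\Gamma$, and along $D_\Gamma$ it is the first homology of the compact lower components. Its Deligne extension on $D_\Gamma$ is an extension of $\mathbb{E}^\vee$ by $\mathbb{E}$, where $\mathbb{E}$ is the Hodge bundle of these components. By Mumford's relation \cite{Mu2}, the class $\ch(\mathbb{E})+\ch(\mathbb{E}^\vee)$ is constant. The same argument, applied to the whole curve, treats $\CK$.
\end{proof}

Near a point with levels $0,\dots,L$, we have a flag
\[
\CK=\CK_0\supset\CK_1\supset\dots\supset\CK_L\supset\CK_{L+1}=0,\qquad \CK_i:=\CK_{\Gamma_i},
\]
and likewise flags $\BK_i$ and $\BH_i$. The sheaves
\[
\CK':=\sum_{i=0}^L\tau_i^{-1}\CK_i
\]
are locally free. They glue to a vector bundle on $\Bbar$, because the $i$-th summand is contained in the preceding one away from $D_{\Gamma_i}$.

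\begin{lemma}\label{chern}
We have $\ch(\CK')=\sum_{a=1}^N e^{E_a}$.
\end{lemma}

\begin{proof}
For a tuple $j=(j_\Gamma)$ with $0\leq j_\Gamma\leq\ell_\Gamma$, let
\[
F_j:=\CK'\cap\CK\Big(\sum j_\Gamma D_\Gamma\Big),\qquad I:=\{\Gamma\mid j_\Gamma>0\},\qquad D_I:=\bigcap_{\Gamma\in I}D_\Gamma .
\]
Filter $\CK'$ by the sums of the $F_j$ with $\sum j_\Gamma$ bounded. In a local basis adapted to the flag, every $F_j$ is a direct sum of monomial fractional ideals. It follows that the associated graded sheaf is
\[
\bigoplus_j\Big(\bigcap_{\Gamma\in I}\CK_\Gamma\Big)_{|D_I}\otimes\CO\Big(\sum j_\Gamma D_\Gamma\Big),
\]
where the term $j=0$ is $\CK$. Along $D_I$ the bundles $\CK_\Gamma$ are nested. By Lemma \ref{flat}, their intersection has constant Chern character $\min_{\Gamma\in I}r_\Gamma$.

The bundle $\bigoplus_a\CO(E_a)$ has an analogous filtration, with trivial bundles of the same ranks in place of these intersections. By Grothendieck--Riemann--Roch for the embeddings $D_I\subset\Bbar$, the two graded sheaves have the same Chern character.
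\end{proof}

\subsection{The section}\label{section}
Integration defines a section $s$ of $\CK'^\vee\otimes\CO(1)$ over $B$, with zero locus $H$. We study it near a boundary point with levels $0,\dots,L$.

Let $\gamma\in\BH_i$, and let $\lambda_e$ be the vanishing cycles. With the sign convention that makes it single-valued,
\[
\widehat\gamma:=\gamma-\sum_e\frac{\log u_e}{2\pi\sqrt{-1}}\,\langle\gamma,\lambda_e\rangle\,\lambda_e
\]
is a section of the Deligne extension of $\BH_i$. The sections $\widehat\gamma$ with $\gamma\in\BK_i$ generate $\CK_i$.

We represent $\gamma$ by a chain in the levels $\geq i$. At a node $xy=u_e$ crossed by this chain,
\[
\omega/\tau_i=\big(G_0+xG_1(x)+yG_2(y)\big)\frac{dx}{x},
\]
where $G_0,G_1,G_2$ are holomorphic and also depend on the base. The integral across the node is $\pm G_0\log u_e$ plus a holomorphic function. The correction term of $\widehat\gamma$ removes the logarithm. Hence
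\[
\Pi_i(\gamma):=\int_{\widehat\gamma}\omega/\tau_i
\]
is holomorphic, and $s$ extends to $\Bbar$.

On the boundary stratum through our point, $\Pi_i$ vanishes on $\BH_{i+1}$. The section $s$ vanishes at a point of this stratum if and only if $\Pi_i$ vanishes there on $\BK_i$ for every $i$. If $e$ is a horizontal node of level $i$, then $\lambda_e\in\BK_i$, and $\Pi_i(\lambda_e)$ is a non-zero multiple of the residue at $e$. So $s$ does not vanish.

Assume now that there are no horizontal nodes. Then $G_0$ vanishes on the stratum, and $\Pi_i(\gamma)$ is the period of the level $i$ differential over the part of $\gamma$ on that level.

Every relative period of this differential arises in this way. Indeed, a component with no edge leading down carries a point of $Z$. Otherwise all its special points would have order at most $-2$, which contradicts stability. A path ending at a downward node can therefore be continued through lower levels to a point of $Z$.

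Consider the $(\BC^*)^{L+1}$-bundle over the stratum which records the scale of every level. By the preceding paragraph, the locally defined map $(\Pi_0,\dots,\Pi_L)$ from this bundle to
\begin{equation}\label{coordinates}
\bigoplus_{i=0}^L \operatorname{Hom}(\BH_i/\BH_{i+1},\BC)
\end{equation}
is an immersion. Both sides have dimension $\dim B+1$, so it is a local isomorphism.

Since $\BK_i/\BK_{i+1}$ embeds in $\BH_i/\BH_{i+1}$, the equation $s=0$ consists of $N$ independent linear equations in these coordinates. Thus the restriction of $s$ to every stratum, including $B$, is transverse to the zero section. The zero scheme of $s$ is therefore smooth of codimension $N$ and transverse to the boundary, so it equals $\widehat H$. By Lemma \ref{chern},
\[
[\widehat H]=c_N\big(\CK'^\vee\otimes\CO(1)\big)=\sP .
\]
This proves Proposition \ref{product}. \qed

\subsection{Branch points}
We return to the case $H=H_\ue$.

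\begin{lemma}\label{branch}
The branch map extends to $\rho\colon\widehat H\to\Mbar_{0,k+1}$. For every $\alpha$, the class $\rho^*\alpha$ is the restriction of a polynomial $\sQ_\alpha$ in the divisors $\sD_\Gamma$.
\end{lemma}

\begin{proof}
For $a\neq b$, the difference $f(Z_a)-f(Z_b)$ is a nowhere vanishing section of $\CO(1)$ over $H$. It is the period over a path $\gamma$ from $Z_b$ to $Z_a$, whose class is well defined and non-zero modulo $\BK$.

We compute its order along a component of $D_\Gamma\cap\widehat H$ in the coordinates (\ref{coordinates}). If $\gamma\notin\BK+\BH_\Gamma$, then $\Pi_0(\gamma)$ is a non-zero linear function on the subspace $s=0$, so the order is $0$. Otherwise we may take $\gamma\in\BH_\Gamma$. Then $\gamma\notin\BK_\Gamma$, so $\Pi_1(\gamma)$ is a non-zero linear function on this subspace, and the order is $\ell_\Gamma$. Which case occurs depends only on $\Gamma$, $a$ and $b$.

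At a boundary point, the graphs $\Gamma_i$ of the second kind form an initial segment of $\Gamma_1,\dots,\Gamma_L$. Hence each difference is locally a unit times some $\tau_i$, and any set of differences generates a principal ideal. The space $\Mbar_{0,k+1}$ is the blow-up of $\BP(\BC^k/\BC)$ along the product of the ideals of the partial diagonals. Therefore $\rho$ extends.

The multiplicity along $D_\Gamma\cap\widehat H$ of the pullback of a boundary divisor is determined by the orders of the differences, so it depends only on $\Gamma$. Since boundary divisors generate $\CH^*(\Mbar_{0,k+1})$, the lemma follows.
\end{proof}

The parity is locally constant on $B$, so it splits the smooth stack $\Bbar$ into open and closed substacks $\Bbar^{\,\pm}$. The map $\widehat H\to\Hbar_\ue$ is birational. By Proposition \ref{product} and Lemma \ref{branch},
\begin{equation}\label{formula}
\sH^\pm_\ue(\alpha)=\pi_*\big(\sQ_\alpha\sP\cap[\Bbar^{\,\pm}]\big).
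\end{equation}

\section{Proof of Theorem \ref{equi}}

\subsection{Idea of the proof}
We extend the classes $\sP$ and $\sQ_\alpha$ to a blow-up of $M$. We then show that (\ref{formula}) remains true when the stratum is replaced by the virtual class of $X$. This virtual class is a pullback of the zero section of $J$, whose behaviour under multiplication by two is known.

\subsection{Depths}\label{depths}
The following construction applies to any even signature. It is the compact type case of the rubber space of \cite{MW}; see \cite{CGHMS} for its relation to $\Bbar$.

Let $T$ be the dual tree of a curve in $M$. There is a unique assignment of orders to the half-edges such that the two orders at an edge add up to $-2$, and the orders at a vertex $v$, markings included, add up to $2g_v-2$. These orders are even. At an edge $e$ they are therefore $\kappa_e-1$ and $-\kappa_e-1$ with $\kappa_e\geq1$. We denote the corresponding ends of $e$ by $e^+$ and $e^-$.

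We give $M$ its boundary logarithmic structure. Let $\delta_e$ be the length of $e$, that is, the class of its smoothing parameter in the characteristic monoid. The \emph{depth} $\beta$ is the function on vertices determined, up to a constant, by
\[
\beta(e^-)-\beta(e^+)=\kappa_e\delta_e .
\]
We subdivide the cone of edge lengths of every tree along the hyperplanes $\beta(v)=\beta(w)$. These subdivisions are compatible with faces and automorphisms. They define a proper birational toroidal modification,
\[
b\colon\widetilde M\to M .
\]

At a point of $\widetilde M$ the depths are totally ordered. We normalise their values to be
\[
0=\beta_0<\beta_1<\dots<\beta_L .
\]
Thus $T$ acquires levels, and hence two-level trees $\Gamma_1,\dots,\Gamma_L$. The stratum of $\widetilde M$ with this level tree has codimension $L$, and it is smooth over the stratum $M_T\subset M$ of curves with dual tree $T$.

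A global section $\varphi$ of the characteristic monoid of a logarithmic stack defines a line bundle $\CO(\varphi)$, with a section that vanishes exactly where $\varphi\neq0$. We also write $\varphi$ for its first Chern class. For a two-level tree $\Gamma$, let $\sD_\Gamma$ be the section on $\widetilde M$ which equals $\beta_i-\beta_{i-1}$ at points where $\Gamma=\Gamma_i$, and is zero elsewhere.

The piecewise linear function $\beta$ defines a line bundle on the universal curve over $\widetilde M$,
\[
\CT:=\omega_C\Big(-\sum m_ip_i\Big)\otimes\CO_C(-\beta).
\]
It has degree zero on every component, and it represents $\sigma$. We set $\xi:=c_1(p_1^*\CT)$, which is given by the right-hand side of (\ref{xi}). Definition \ref{defP} now defines $E_a$ and $\sP$ on $\widetilde M$. We define $\sQ_\alpha$ on $\widetilde M$ by the same polynomial as before, omitting graphs that are not trees.

Let $\Bbar^{\,\ct}:=\pi^{-1}(M)$. The equations $u_e^{\kappa_e}=\tau_{i'}/\tau_i$ show that on $\Bbar^{\,\ct}$ the depth of level $i$ is the class of $\tau_i$. Hence $\pi$ lifts to a proper map
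\[
\widetilde\pi\colon\Bbar^{\,\ct}\to\widetilde M,
\]
under which $\sD_\Gamma$, $\xi$, $\sP$ and $\sQ_\alpha$ pull back to the classes with the same names.

\begin{lemma}\label{sorting}
Let $\varphi_1,\dots,\varphi_N$ and $\varphi'_1,\dots,\varphi'_N$ be global sections of the characteristic monoid of a logarithmic stack. Assume that at every point they are pairwise comparable, and that the two lists agree up to a permutation. Then, for every divisor class $x$,
\[
\prod_a(x+\varphi_a)=\prod_a(x+\varphi'_a)
\]
as operators on Chow groups.
\end{lemma}

\begin{proof}
Let $\varphi,\varphi'$ be pointwise comparable, with minimum $\mu$ and maximum $\nu$. Then $\varphi+\varphi'=\mu+\nu$. The sections of $\CO(\varphi-\mu)$ and $\CO(\varphi'-\mu)$ have no common zero, so $(\varphi-\mu)(\varphi'-\mu)=0$. Hence
\[
(x+\varphi)(x+\varphi')=(x+\mu)(x+\nu).
\]
Finitely many such replacements sort each list at all points simultaneously, and the two sorted lists coincide.
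\end{proof}

\subsection{Holomorphic vertices}
We now use the signature (\ref{signature}), and set $\widetilde X:=b^{-1}(X)$. A curve in $M_T$ belongs to $X$ if and only if each of its components carries a differential with the assigned orders. We call a vertex \emph{holomorphic} if all its orders are non-negative.

\begin{lemma}\label{vanishing}
Let $W\subset\widetilde X$ be an integral closed substack whose generic tree $T$ has a holomorphic vertex $v$. Then $\sP\cap[W]=0$ in $\CH_*(W)$.
\end{lemma}

\begin{proof}
We may replace $W$ by an integral stack which is proper, surjective and generically finite over it. So we assume that $T$ is labelled over $W$. The vertex $v$ then determines a family of subcurves $C_v\subset C$ of genus $h\geq1$. At a point of $W$, the dual tree $T'$ contains the dual tree $T'_v$ of $C_v$. We give $W$ the logarithmic structure pulled back from $\widetilde M$.

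We first factor $\sP$. Let $r_i$ be the rank of $\BK_i$ for the level tree $T'$. In the list $E_1,\dots,E_N$, the value $\beta_i$ occurs $r_i-r_{i+1}$ times. Moreover,
\begin{equation}\label{inequality}
r_i-r_{i+1}\geq\sum_{w\text{ of level }i}2g_w .
\end{equation}
Indeed, choose a symplectic system of closed curves on each component of level $i$. Their classes lie in $\BK_i$. They are independent modulo $\BK_{i+1}$, since their intersection matrix is non-degenerate and they do not meet the lower levels.

Let $F_1\geq\dots\geq F_{2h}$ be the depths of the vertices $w\in T'_v$, each repeated $2g_w$ times. Under generisation, vertices that merge acquire equal depths, and their genera add. Hence the $F_a$ are global sections on $W$. By (\ref{inequality}), they form a sublist of $E_1,\dots,E_N$ at every point. The complementary list, once sorted, also consists of global sections $F'_1,\dots,F'_{N-2h}$. By Lemma \ref{sorting},
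\begin{equation}\label{factor}
\sP_{|W}=\prod_{a=1}^{2h}(-\xi-F_a)\cdot\prod_{a=1}^{N-2h}(-\xi-F'_a).
\end{equation}

It remains to show that the first factor vanishes. We apply Sections \ref{sectionperiods} and \ref{depths} to the holomorphic signature at $v$, with the partition into singletons. We denote the resulting objects by $\Bbar_v$, $\widetilde M_v$, $\CT_v$, $\xi_v$, $E^v_a$ and $\sP_v$. The depths on $T'_v$ are totally ordered, so $C_v$ defines a map $W\to\widetilde M_v$.

Let $\beta_v$ be the minimal depth on $T'_v$. For the signature at $v$, the number $r_\Gamma$ of a two-level tree is twice the sum of the genera of its lower vertices. Therefore
\[
F_a=\beta_v+E^v_a .
\]
All edges adjacent to $v$ lead down, and restricting $\CT$ to $C_v$ gives
\[
\CT_{|C_v}=\CT_v\otimes\CO(-\beta_v).
\]
Since $W$ lies over $X$, the bundle $\CT$ is trivial on the fibers, and so it is a pullback from $W$. Restricting it to $p_1$ and to the first special point of $C_v$, we obtain $\xi=\xi_v-\beta_v$. The first factor of (\ref{factor}) is thus
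\[
\prod_{a=1}^{2h}(-\xi_v-E^v_a)=\sP_v .
\]

The generic point of $W$ maps to the open stratum $B_v$. After one more replacement of $W$, the map to $\widetilde M_v$ factors through $\Bbar^{\,\ct}_v$. A non-zero holomorphic differential is never exact. Hence Proposition \ref{product} gives $\sP_v=0$ on the smooth stack $\Bbar_v$, and its pullback to $W$ vanishes.
\end{proof}

\subsection{Virtual class}
The Gysin pullback of the zero section of $J$ along $\sigma b$ defines a class of dimension $2g-3+n=\dim B$,
\[
[\widetilde X]^\vir:=0^![\widetilde M]\in\CH_*(\widetilde X).
\]

\begin{proposition}\label{virtual}
In $\CH_*(X)$, we have
\[
b_*\big(\sQ_\alpha\sP\cap[\widetilde X]^\vir\big)=\pi_*\big(\rho^*\alpha\cap[\Hbar^{\,\ct}_\ue]\big).
\]
\end{proposition}

\begin{proof}
For a signature with a pole, the zero scheme of the Abel--Jacobi section over smooth curves is smooth, of codimension equal to the genus \cite{FP,Sch}. Hence $[\widetilde X]^\vir$ restricts to $[B]$ over $M_{g,n}$. By excision,
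\[
[\widetilde X]^\vir=\widetilde\pi_*[\Bbar^{\,\ct}]+\sum_W c_W[W],
\]
where the $W\subset\widetilde X$ are integral, lie in the boundary, and have dimension $\dim B$.

Let $T$ be the generic level tree of such a $W$, with $L\geq1$. Suppose that $T$ has no holomorphic vertex. Then $X\cap M_T$ has codimension $\sum g_v=g$ in $M_T$. The stratum of $\widetilde M$ containing the generic point of $W$ is smooth over $M_T$, so it meets $\widetilde X$ in dimension $\dim B-L$. This is a contradiction.

By Lemma \ref{vanishing}, all the classes $[W]$ are therefore annihilated by $\sP$. The remaining term is evaluated by Proposition \ref{product} and Lemma \ref{branch}.
\end{proof}

\subsection{Multiplication by two}
Let $\widetilde S:=\widetilde M\times_MS$. We keep the notation $q$, $\iota$, $\sigma$ and $\sigma'$ for the induced maps. Since $2\sigma'=\sigma q$, we have
\[
q^{-1}(\widetilde X)=\sigma'^{-1}(J[2]).
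\]
This stack contains $\iota(\widetilde X)=\sigma'^{-1}(0)$ as an open and closed substack. Both $q$ and $[2]$ are \'etale, so the Gysin pullback of the zero section along $\sigma'$ is the restriction of $q^*[\widetilde X]^\vir$ to this substack. Thus
\[
\iota_*[\widetilde X]^\vir=\sigma'^*[0]\cap[\widetilde S]\ \in\CH_*(\widetilde S).
\]

By \cite{DM}, the zero section of an abelian scheme of relative dimension $g$ satisfies $[2]^*[0]=4^g[0]$ in the rational Chow ring. Therefore
\[
\iota_*[\widetilde X]^\vir=4^{-g}\cdot\sigma'^*[2]^*[0]\cap[\widetilde S]=4^{-g}\cdot q^*[\widetilde X]^\vir\ \in\CH_*(\widetilde S).
\]
We cap this identity with $q^*(\sQ_\alpha\sP)$ and push it forward to $S$. By Proposition \ref{virtual}, the result is the first formula of Theorem \ref{equi}.

The even and odd parts of $S$ have degrees $2^{g-1}(2^g\pm1)$ over $M$. Restricting the first formula to them and applying $q_*$ gives the second. \qed

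\section{Proof of Theorem \ref{taut}}

\subsection{Generalised strata}
The levels of a multi-scale differential belong to generalised strata in the sense of \cite[Section 4]{CMZ}. These parametrise differentials on possibly disconnected curves, up to a common scalar, such that certain sums of residues vanish. Their multi-scale compactifications $\Bbar$ are smooth, satisfy (\ref{xi}), and have forgetful maps
\[
\pi\colon\Bbar\to\prod_v\Mbar_{g_v,n_v}.
\]
A class on this product is called tautological if it lies in the image of $\bigotimes_vR^*(\Mbar_{g_v,n_v})$.

Assume that all orders are even. Let $\epsilon\colon\Bbar\to\{\pm1\}$ be the product of the parities of the connected components of the curve. We use the following four results.

\begin{enumerate}
\item[(a)] If the curve is connected and there are no residue conditions, then $\pi_*(\epsilon[\Bbar])$ is tautological \cite{HPS}.

\item[(b)] Let $\Bbar_0$ be obtained from $\Bbar$ by dropping one residue condition. Then either $\Bbar=\Bbar_0$, or $\Bbar$ is a divisor in $\Bbar_0$ whose class is a linear combination of $\xi$ and the $\sD_\Gamma$ \cite[Section 8]{CMZ}.

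\item[(c)] Let $\Bbar^\top$ and $\Bbar^\bot$ be the generalised strata of the two levels of a graph $\Gamma$. After labelling $\Gamma$, the interior of $D_\Gamma$ is a finite cover of $B^\top\times B^\bot$. Its fiber is the set of $\prod_e\kappa_e$ prong-matchings modulo a free action of $\mathbb{Z}/\ell_\Gamma$. Let $Y_\Gamma$ be the normalised closure of the graph of this covering. On $Y_\Gamma$, the classes $\xi$ and $\sD_{\Gamma'}$, including $\sD_\Gamma$, are pullbacks of linear combinations of $\xi^\top$, $\xi^\bot$ and the two-level divisors of the two factors \cite[Sections 4, 7 and 8]{CMZ}.

\item[(d)] If some $\kappa_e$ is even, then half of the prong-matchings give each parity. If all $\kappa_e$ are odd, then every prong-matching has parity $\epsilon^\top\epsilon^\bot$ \cite[Proposition 1.1]{Wo}. For a disconnected curve, this is applied to each connected component.
\end{enumerate}

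\subsection{Signed pushforwards}

\begin{lemma}\label{signed}
Let $\Bbar$ be a generalised stratum with even orders, and let $A$ be a polynomial in $\xi$ and the $\sD_\Gamma$. Then $\pi_*(\epsilon A\cap[\Bbar])$ is tautological.
\end{lemma}

\begin{proof}
We argue by induction on $\chi=\sum_v(2g_v-2+n_v)$. We may assume that $A$ is a monomial.

Suppose first that $A=\sD_\Gamma A'$. By (c), the restriction of $A'$ to $Y_\Gamma$ is the pullback of a sum of classes $A^\top\boxtimes A^\bot$, whose factors are polynomials of the same kind. By (d), the pushforward of $\epsilon[Y_\Gamma]$ to $\Bbar^\top\times\Bbar^\bot$ is zero if some $\kappa_e$ is even. Otherwise it equals
\[
\frac{\prod_e\kappa_e}{\ell_\Gamma}\cdot\epsilon^\top[\Bbar^\top]\boxtimes\epsilon^\bot[\Bbar^\bot].
\]
In the second case, both levels have even orders and smaller $\chi$. The map from $Y_\Gamma$ to the moduli of curves factors through the gluing map of $\Gamma$. The claim follows from the induction hypothesis.

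It remains to treat $A=\xi^j$. For this we use a second induction, on the number of residue conditions. If there is at least one, then (b) expresses our class through monomials on $\Bbar_0$. These are covered by the second induction or by the first case.

If there are no residue conditions, then (\ref{xi}), the projection formula and the first case reduce the claim to $j=0$. For a connected curve, this is (a). For a disconnected curve, the components can be rescaled independently. Then $\pi$ has positive-dimensional fibers, and the pushforward is zero.
\end{proof}

By (\ref{formula}) and Lemma \ref{signed}, the difference $\sH^+_\ue(\alpha)-\sH^-_\ue(\alpha)$ is tautological. The sum is tautological by \cite{FaP}. This proves Theorem \ref{taut}. \qed

\section{Covers from a general curve}

\subsection{Arbitrary odd profiles}
We count covers up to automorphisms of $\BP^1$.

\begin{corollary}\label{count}
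Let $C$ be a general curve of genus $g\geq2$.
\begin{enumerate}
\item If $C$ admits a cover with profile $\ue$, then every theta characteristic of $C$ is of the form $\theta_f$ for such a cover.
\item If $k+1=3g$, then every theta characteristic of $C$ arises from the same number of covers. In particular, the total number of covers is divisible by $4^g$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $S_g\to M_g$ be the cover that parametrises theta characteristics. The preimage of $M_g$ in $M$ is proper over $M_g$. Over this preimage, $S$ is the pullback of $S_g$, because the two finite \'etale covers agree over $M_{g,n}$.

Assume that $H_\ue$ dominates $M_g$. Let $A$ be an ample class on $\Mbar_{g,n}$, and let $e=\dim H_\ue-(3g-3)$. The class $A^e\cdot\sH_\ue(1)$ pushes forward to $c\,[M_g]$ with $c>0$. By Theorem \ref{equi}, the class $A^e\cdot\widetilde\sH_\ue(1)$ pushes forward to $4^{-g}c\,[S_g]$. Hence $H_\ue$ dominates both components of $S_g$, which proves (1).

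If $k+1=3g$, then $e=0$. The numbers $c$ and $4^{-g}c$ then count labelled covers, without and with a prescribed theta characteristic. Relabelling acts freely on labelled covers from $C$ and preserves $\theta_f$. This proves (2).
\end{proof}

\begin{remark}
If $k+1=3g-1$, then the pushforwards of $\sH^\pm_\ue(1)$ to $\Mbar_g$ are effective divisors. For $g\geq3$, Theorem \ref{equi} shows that their coefficients of $\lambda,\delta_1,\dots,\delta_{\lfloor g/2\rfloor}$ are in the ratio $(2^g+1):(2^g-1)$.
\end{remark}

\subsection{Triple ramification}
Let $g\geq3$, and let all the partitions be $(3,1^{d-3})$. There are $g+d-1$ branch points. By \cite{MV}, the Hurwitz space dominates $M_g$ if and only if $d\geq2g+1$. For $d=2g+1$, the number of covers from a general curve is the alternating Catalan number of \cite{FMNP},
\[
\mathfrak{A}_g=16^g\sum_{i=0}^g(-2)^i\binom{g}{i}C_{2g-i},\qquad C_j=\frac{1}{j+1}\binom{2j}{j}.
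\]
Corollary \ref{count} gives the following refinement.

\begin{corollary}
Each of Fried's two components dominates $M_g$ if and only if $d\geq2g+1$. For $d=2g+1$, the numbers of even and odd covers from a general curve are
\[
\mathfrak{A}_g^\pm=2^{3g-1}(2^g\pm1)\sum_{i=0}^g(-2)^i\binom{g}{i}C_{2g-i}.
\]
\end{corollary}

\subsection{Genus three}
A general plane quartic has $\mathfrak{A}_3=32768$ covers of degree seven with nine triple ramification points. Each of its $64$ theta characteristics arises from $512$ of them. Thus
\[
\mathfrak{A}_3^+=36\cdot512=18432,\qquad \mathfrak{A}_3^-=28\cdot512=14336,
\]
and every bitangent accounts for exactly $512$ covers.

\end{document}
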